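\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\gfour}{g_4^{\mathrm{top}}}
\newcommand{\gsm}{g_4^{\mathrm{sm}}}
\newcommand{\gsh}{g_{\mathrm{sh}}^0}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

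\title{Topological Shake Genus and Slice Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge1$ we construct knots with diffeomorphic $0$-traces, one of smooth slice genus $g$ and the other of topological slice genus greater than $g$. Hence the topological $0$-shake genus and the topological slice genus are different invariants. The lower bound comes from a mod $2$ count of flat $U(2)$ connections on topological $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The \textit{$0$-trace} $X_0(K)$ of a knot $K\subset S^3$ is the union of $B^4$ and a $2$-handle attached along $K$ with the Seifert framing. The \textit{topological $0$-shake genus} $\gsh(K)$ is the least genus of a closed, connected, oriented, locally flat surface generating $H_2(X_0(K);\Z)$. A surface in $B^4$ with boundary $K$ can be closed up by the core of the handle, so
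\begin{equation}\label{eq:basic}
    \gsh(K)\le\gfour(K)\le\gsm(K),
\end{equation}
where $\gfour$ and $\gsm$ are the topological and smooth slice genera.

Whether the $0$-shake genus equals the slice genus is asked in \cite[Problem 1.41]{Kir97}. Piccirillo \cite{Pic19} answered the smooth version negatively. She found knots with diffeomorphic $0$-traces and different smooth slice genera. Her obstruction is Rasmussen's invariant, which does not constrain locally flat surfaces. In the topological category, Feller-Park-Powell \cite[Theorem 1.5]{FPP} proved that the two genera agree if all surfaces are required to have infinite cyclic complement group, and they record the unrestricted case as open. At nonzero framings, genus can often be exchanged for intersections with the cocore of the handle, as shown by Feller-Miller-Nagel-Orson-Powell-Ray \cite{FMNOPR} and Shen \cite{She26}. Their constructions do not reach framing zero. The difficulty there is that the standard lower bounds for $\gfour$, such as those from Levine-Tristram and Casson-Gordon signatures, are determined by the boundary of the $0$-trace.

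We settle the topological problem.

\begin{theorem}\label{main}
    For every $g\ge1$ there are infinitely many pairs of knots $K,K'$ such that $X_0(K)$ and $X_0(K')$ are orientation-preservingly diffeomorphic and
    \[
        \gfour(K')=\gsm(K')=g<\gfour(K).
    \]
\end{theorem}

\begin{corollary}\label{main-shake}
    The knots $K$ of Theorem \ref{main} satisfy $\gsh(K)=g<\gfour(K)$. Their topological $0$-shake genus is attained by a smoothly embedded surface.
\end{corollary}

In the language of \cite{She26}, the genus-intersection profile of $K$ at framing zero has a drop. That of $K'$, which has the same trace, does not.

The obstruction applies to double branched covers. Let $\Sigma$ be a rational homology $3$-sphere. A \textit{negative filling} of $\Sigma$ is a negative definite topological $4$-manifold $Y$ with $\partial Y=\Sigma$ and with $H_1(Y;\Z)$ finite of odd order. For an orthogonal or unitary representation $V$ of $\pi_1(\Sigma)$, set
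\begin{equation}\label{eq:index}
    \ind(V)=\tfrac12\bigl(h^0(\Sigma;V)-h^1(\Sigma;V)-\dim V-\sigma(\Sigma;V)\bigr).
\end{equation}
Here $h^i$ is the dimension of $H^i$, and $\sigma(\Sigma;V)$ is the Atiyah-Patodi-Singer signature defect, normalized in \eqref{eq:aps}. Dimensions are real for orthogonal representations and complex for unitary ones. A \textit{character} is a homomorphism to $U(1)$. We write $\fu$ for the Lie algebra of $U(2)$, with an invariant inner product, and $\lambda$ for the equivariant intersection form on $\pi_2$.

\begin{theorem}\label{obstruction}
    Let $Y$ be a negative filling of $\Sigma$. Let $\beta_s\colon\pi_1(\Sigma)\to U(2)$, for $0\le s\le1$, be a real analytic path of representations with $\ind(\Ad\beta_s)=0$ for all $s$. Suppose that $\beta_0=\chi\oplus1$ for a character $\chi$ that extends over $Y$. If $S\in\pi_2(Y)$ and $\lambda(S,S)$ is the image of an element $\theta\in\Z[\pi_1(\Sigma)]$, then
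    \[
        \langle\Ad\beta_1(\theta)v,v\rangle\le0\qquad\text{for all }v\in\fu.
    \]
\end{theorem}

We prove this by counting the extensions of $\beta_s$ over $Y$ modulo $2$. The count is odd at $s=0$ and is independent of $s$. It vanishes at $s=1$ if the conclusion fails.

The count at a reducible connection follows the gauge-theoretic arguments that Fintushel-Stern \cite{FS87}, Mati\'c \cite{Mat88} and Ruberman \cite{Rub88} used for smooth manifolds. We replace the anti-self-duality equation by a finite system of equations in $U(2)$, in the spirit of Gerstenhaber-Rothaus \cite{GR62}. The idea of discarding the negative half of an isotropic obstruction is taken from Donaldson-Thomas theory on Calabi-Yau fourfolds, as developed by Borisov-Joyce \cite{BJ17}.

To obtain Theorem \ref{main}, we build two slice knots with a common $0$-trace and with meridians $\mu$ and $\nu$. We then infect along $\nu$ by $g$ trefoils. For the second knot this is a connected sum. For the first, a genus-$g$ slice surface would give a negative filling containing a spherical class of self-intersection $-(1+\nu^2+\nu^{-2})$. The element $\nu^2$ is null-homologous in the double branched cover, so characters do not detect it. A nonabelian deformation of a character does.

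\vspace{6pt}
\paragraph{Organization}
Section \ref{sec:index} collects two homological lemmas. Section \ref{sec:count} defines the count and proves Theorem \ref{obstruction}. Section \ref{sec:knots} constructs the knots, and Section \ref{sec:bounds} proves Theorem \ref{main} and Corollary \ref{main-shake}. Section \ref{sec:scope} explains what the method leaves open.

\section{Twisted signatures and characters}\label{sec:index}

Unless stated otherwise, manifolds are compact, connected, oriented and topological. For an orthogonal or unitary local system $V$ on a $4$-manifold $Y$, let $b^\pm(Y;V)$ be the positive and negative indices of the cup product form on $H^2(Y,\partial Y;V)$. Then
\begin{equation}\label{eq:aps}
    b^+(Y;V)-b^-(Y;V)=\sigma(Y)\dim V+\sigma(\partial Y;V),
\end{equation}
where the last term depends only on the restriction of $V$ to $\partial Y$. For smooth $Y$ this is \cite[Theorem 2.4]{APS}. Any $Y$ becomes smoothable after connected sum with a suitable closed simply connected manifold \cite[Section 8.6]{FQ}. Such a sum changes both sides equally, so \eqref{eq:aps} holds in general.

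Write $e(Y)$ for the Euler characteristic. Negative fillings and rational homology balls both satisfy $e(Y)+\sigma(Y)=1$.

\begin{lemma}\label{index-formula}
    Suppose that $\partial Y=\Sigma$ and $e(Y)+\sigma(Y)=1$. Every orthogonal or unitary local system $V$ on $Y$ satisfies
    \[
        \ind(V|_\Sigma)=h^1(Y,\Sigma;V)-h^2(Y,\Sigma;V)+b^-(Y;V).
    \]
\end{lemma}

\begin{proof}
We omit $V$ from the notation for cohomology. The radical of the cup product form is the image of $H^1(\Sigma)$. If its dimension is $z$, then $h^2(Y,\Sigma)=b^++b^-+z$. Duality and the exact sequence of the pair give
\[
    h^3(Y,\Sigma)-h^4(Y,\Sigma)=h^1(Y)-h^0(Y)=h^1(Y,\Sigma)+h^1(\Sigma)-h^0(\Sigma)-z.
\]
Therefore
\[
    e(Y)\dim V=-2h^1(Y,\Sigma)+h^0(\Sigma)-h^1(\Sigma)+b^++b^-+2z.
\]
Combining this with \eqref{eq:aps} and \eqref{eq:index} gives $\ind(V|_\Sigma)=h^1(Y,\Sigma)-b^+-z$.
\end{proof}

\begin{lemma}\label{linear-conditions}
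    Let $\Sigma$ bound a negative filling $Y$ and a rational homology ball $Q$. Suppose that every character of $\pi_1(\Sigma)$ that extends over $Y$ also extends over $Q$. Then there are $b_2(Y)$ classes in $H_1(\Sigma;\Z)$ such that every character that extends over $Q$ and is trivial on these classes extends over $Y$.
\end{lemma}

\begin{proof}
Let $P_Y$ and $P_Q$ be the kernels of the maps from $H_1(\Sigma;\Z)$ to $H_1(Y;\Z)$ and $H_1(Q;\Z)$. Since $U(1)$ is divisible, a character extends over a filling exactly when it is trivial on the corresponding kernel. The hypothesis thus says that $P_Q\subset P_Y$.

The group $P_Y$ is the image of $H_2(Y,\Sigma;\Z)$. The linking form on $P_Y$ is computed by rational intersection numbers of relative classes, and these vanish on torsion. So the torsion subgroup of $H_2(Y,\Sigma;\Z)$ maps into
\[
    P_Y^\perp\subset P_Q^\perp=P_Q,
\]
where the equality holds because $Q$ is a rational homology ball. Hence $P_Y/P_Q$ is generated by $b_2(Y)$ elements.
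\end{proof}

\section{A count of flat connections and its deformation}\label{sec:count}

Fix a negative filling $Y$ of $\Sigma$ and a base point in $\Sigma$. Compact manifolds have the homotopy type of finite complexes \cite{KS77}. We may therefore model $Y$, up to homotopy equivalence relative to $\Sigma$, by attaching finitely many cells of positive dimension to $\Sigma$. Let the $1$-cells be based loops $e_1,\dots,e_a$. Let the $2$-cells be attached along words $w_1,\dots,w_b$ in the $e_i$ and elements of $\pi_1(\Sigma)$.

Let $I$ be a point or $[0,1]$, and let $\beta_s\colon\pi_1(\Sigma)\to U(2)$ depend real analytically on $s\in I$. Evaluating the words gives an analytic map
\[
    w\colon I\times U(2)^a\longrightarrow U(2)^b.
\]
Put $M=w^{-1}(1)$. This set is compact, and a point $x\in M$ over $s$ is an extension $\rho_x$ of $\beta_s$ to $\pi_1(Y)$. Near $M$, define $f=\log w$, with values in $\fu^b$.

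For $x\in M$, the cellular cochain complex of $(Y,\Sigma)$ with coefficients in $\Ad\rho_x$ has
\[
    C^0=0,\qquad C^1=\fu^a,\qquad C^2=\fu^b.
\]
The derivative of $f$ at $x$ in the directions of $U(2)^a$ is the coboundary $C^1\to C^2$. Let $Z_x\subset\fu^b$ be the space of cocycles. Let $q_x$ be the quadratic form on $Z_x$ given by evaluating the cup square on $[Y,\Sigma]$.

\subsection{Isotropy of the obstruction}

\begin{lemma}\label{isotropy}
    Let $x(t)$ be an analytic arc in $I\times U(2)^a$ with $x=x(0)\in M$. Suppose that
    \[
        f(x(t))=t^my+O(t^{m+1}),\qquad m\ge1.
    \]
    Then $y\in Z_x$ and $q_x(y)=0$. Moreover, $y$ evaluates to zero on every element of $\pi_2(Y)$.
\end{lemma}

\begin{proof}
Let $U_m$ be the Lie group of $(m-1)$-jets at $t=0$ of paths in $U(2)$. Its Lie algebra is $\fu[t]/(t^m)$, and $U_m/U(2)$ is contractible. The relations hold modulo $t^m$ along the arc. The arc therefore defines a homomorphism $\pi_1(Y)\to U_m$, and so a flat $U_m$-bundle on $Y$.

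Choose an interior point $p\in Y$ and a smooth structure on $Y\setminus\{p\}$, which exists by \cite[Section 8.2]{FQ}. A smooth reduction of the structure group to $U(2)$ expresses the flat connection as
\[
    A_0+ta_1+\dots+t^{m-1}a_{m-1}.
\]
This is a family of $U(2)$ connections with curvature $O(t^m)$.

Since $U_m/U(2)$ is contractible, we may prescribe the reduction near $p$ and near $\Sigma$. Near $p$ we take it to be parallel, so that the $a_i$ vanish there. On a collar of $\Sigma$, choose a smooth family $B_t$ of flat $U(2)$ connections with holonomy $\beta_{s(t)}$, where $s(t)$ is the $I$-coordinate of $x(t)$. The $(m-1)$-jet of $B_t$ is a flat $U_m$ connection with the same holonomy as ours. It thus determines a reduction on the collar.

Now add the Taylor remainder of $B_t$, multiplied by a cutoff function. We obtain a smooth family $A_t$ of connections on $Y\setminus\{p\}$ whose curvature
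\[
    F_t=t^m\Phi+O(t^{m+1})
\]
vanishes identically on fixed neighborhoods of $\Sigma$ and of $p$. The holonomy of $A_t$ on $\Sigma$ is $\beta_{s(t)}$. Together with $s(t)$, its holonomies along the $e_i$ form an arc $x'(t)$ that agrees with $x(t)$ modulo $t^m$.

By the Bianchi identity, $\Phi$ is closed with respect to $A_0$. It has compact support in the interior, so it defines a class in $H^2(Y,\Sigma;\Ad\rho_x)$. Stokes' theorem gives
\[
    \frac{d}{dt}\int\langle F_t\wedge F_t\rangle=2\int d\langle\dot A_t\wedge F_t\rangle=0.
\]
Hence $\int\langle F_t\wedge F_t\rangle=0$ for all $t$. The coefficient of $t^{2m}$ shows that $[\Phi]$ has cup square zero.

Finally, map a disk $D$ smoothly to $Y\setminus\{p\}$. In a radial gauge on $D$ the connection form of $A_t$ is $O(t^m)$. The holonomy around $\partial D$ is therefore
\begin{equation}\label{eq:holonomy}
    \exp\Bigl(\pm t^m\int_D\Phi+O(t^{m+1})\Bigr),
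\end{equation}
with a sign depending only on conventions. Apply this to the $2$-cells, which we may push off $p$. It shows that the coefficient of $t^m$ in $f(x'(t))$ is a cocycle representing $\pm[\Phi]$. This coefficient differs from $y$ by a coboundary, because the two arcs agree modulo $t^m$ and have the same $I$-coordinate. Thus $y\in Z_x$ and $q_x(y)=0$. Applying \eqref{eq:holonomy} to a disk with constant boundary proves the last assertion.
\end{proof}

\subsection{Negative subspaces and the count}

Fix $S\in\pi_2(Y)$ and $v\in\fu$. The case $v=0$ will define the count, and the general case will be used to show that it vanishes. Represent $S$ by a cellular chain in the universal cover. For $x\in M$, define a linear functional on $\fu^b$ by $\varphi_x(y)=\langle y(S),v\rangle$. Put
\[
    C_x(v)=\{y\in Z_x\mid\varphi_x(y)=0,\ q_x(y)\ge0\}.
\]
After a choice of diagonal approximation, the coboundary, $\varphi_x$ and $q_x$ are all given by fixed finite formulas in $\rho_x$. So the set of pairs $(x,y)$ with $y\in C_x(v)$ is closed in $M\times\fu^b$.

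Call a subspace $N\subset\fu^b$ \textit{$v$-negative at $x$} if $N\cap C_x(v)=0$. This is an open condition on $(x,N)$. Let $c_x(v)$ be the largest dimension of a linear subspace contained in $C_x(v)$. The coboundaries have dimension $4a-h^1(Y,\Sigma;\Ad\rho_x)$. For $x$ over $s$, Lemma \ref{index-formula} therefore gives
\begin{equation}\label{eq:codim}
    c_x(0)=4a-\ind(\Ad\beta_s).
\end{equation}
A $v$-negative subspace has codimension at least $c_x(v)$. We call it \textit{maximal} if equality holds.

\begin{lemma}\label{selection}
    The maximal $v$-negative subspaces at $x$ form a nonempty contractible space. If $c_x(v)$ is constant on $M$, then any continuous choice of such subspaces over a closed subset of $M$ extends over $M$.
\end{lemma}

\begin{proof}
Write $Z_x\cap\ker\varphi_x=P\oplus P'$, orthogonally for $q_x$, with $q_x\ge0$ on $P$ and $q_x$ negative definite on $P'$. Then $\dim P=c_x(v)$. Choose a complement $P''$ to this sum in $\fu^b$. The maximal $v$-negative subspaces are exactly the graphs of the linear maps $L\colon P'\oplus P''\to P$ such that
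\[
    q_x(y)+q_x(Ly)<0\qquad\text{for all }y\in P'\setminus\{0\}.
\]
These maps form a convex set containing $0$.

The maximal $v$-negative subspaces thus form an open subset of a Grassmann bundle over $M$, with contractible fibers. By openness, the fibers vary lower semicontinuously and are equi-locally contractible. The total space is completely metrizable, and the base is metrizable and finite dimensional. Under these hypotheses, Michael's selection theorem \cite[Theorem 1.2]{Mic56} says that sections extend from closed subsets.
\end{proof}

A continuous family of subspaces over $M$ extends to a neighborhood of $M$, since a Grassmannian is a neighborhood retract. The next lemma lets us discard the equations in the negative directions.

\begin{lemma}\label{same-zeros}
    Let $N$ be a continuous family of subspaces of $\fu^b$, defined near $M$ and $v$-negative at every point of $M$. On a sufficiently small neighborhood of $M$, one has $f(x)\in N_x$ only if $x\in M$.
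\end{lemma}

\begin{proof}
Suppose not. Then there are points $x_i\to x\in M$ with $0\ne f(x_i)\in N_{x_i}$. We may assume that $f(x_i)/|f(x_i)|$ converges to a unit vector $u\in N_x$. The closed cone $C_x(v)$ does not contain $u$. So for some $\kappa\in(0,1)$ it meets the cone
\[
    \{y\mid\langle y,u\rangle\ge\kappa|y|\}
\]
only at $0$. The set $\{\langle f,u\rangle>\kappa|f|\}$ is semianalytic and has $x$ in its closure. By the curve selection lemma \cite{Loj65}, there is an analytic arc starting at $x$ that lies in this set for $t>0$. The leading coefficient of $f$ along the arc is a nonzero vector in the displayed cone. It also lies in $C_x(v)$ by Lemma \ref{isotropy}, a contradiction.
\end{proof}

Now let $\beta$ be a single representation with $\ind(\Ad\beta)=0$. Choose a continuous family $N$ of maximal $0$-negative subspaces over $M$, and extend it to a neighborhood. By \eqref{eq:codim}, the quotient $\fu^b/N$ is a bundle of rank $4a$ over an open subset of the $4a$-dimensional manifold $U(2)^a$. By Lemma \ref{same-zeros}, after shrinking the neighborhood, the section $\bar f$ induced by $f$ has the compact zero set $M$. Define
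\[
    n(\beta)\in\Z/2\Z
\]
to be the number of zeros of a transverse, compactly supported perturbation of $\bar f$. If $M$ is empty, then $n(\beta)=0$.

\begin{proposition}\label{invariance}
    The number $n(\beta)$ is independent of the choices. It is constant along a real analytic path $\beta_s$ with $\ind(\Ad\beta_s)=0$ for all $s$.
\end{proposition}

\begin{proof}
Take $I=[0,1]$. By \eqref{eq:codim} and Lemma \ref{selection}, any choices of $N$ at the two ends extend over $M$, and then to a neighborhood of $M$. The resulting section has compact zero set by Lemma \ref{same-zeros}. A transverse perturbation of it gives a compact $1$-dimensional cobordism between the zero sets counted at the ends. A constant path gives the first assertion.
\end{proof}

\subsection{The count at a reducible representation}

\begin{proposition}\label{reducible}
    If a character $\chi$ of $\pi_1(\Sigma)$ extends over $Y$, then $\ind(\chi)\le0$. If equality holds, then $n(\chi\oplus1)=1$.
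\end{proposition}

\begin{proof}
Assume that $j=\ind(\chi)\ge0$, and take $\beta=\chi\oplus1$. The real representation $\Ad\beta$ is the sum of $\chi$ and two trivial summands. So $\ind(\Ad\beta)=2j$, and $c_x(0)=4a-2j$ on $M$.

Conjugation by $\diag(1,-1)$ defines involutions of $U(2)^a$ and $\fu^b$. The map $f$ and the cones $C_x(0)$ are equivariant. The fixed points in $M$ are the pairs of characters of $\pi_1(Y)$ extending $(\chi,1)$. There are $|H_1(Y,\Sigma;\Z)|^2$ of them. This number is odd, since $H_1(Y,\Sigma;\Z)$ is a quotient of $H_1(Y;\Z)$.

We choose $N$ equivariantly. At a fixed point, take the splitting in the proof of Lemma \ref{selection} to be invariant and put $L=0$. Use the same subspace on a small closed invariant neighborhood. Away from the fixed points the Grassmann bundle descends to the orbit space, and the selection theorem extends the choice there. Extend $N$ to a neighborhood of $M$ by extending the orthogonal projections, averaging, and taking spectral projections. By openness we may also assume that $N$ is smooth. Then $\bar f$ is a smooth equivariant section of a bundle of rank $4a-2j$, with zero set $M$.

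Let $\ft\subset\fu$ be the diagonal subalgebra. At a fixed point $x\in M$, the invariant part of the cochain complex is $C^*(Y,\Sigma;\R)\otimes\ft$. We have $H^1(Y,\Sigma;\R)=0$, and the form on $H^2(Y,\Sigma;\R)$ is negative definite. So the coboundary $\ft^a\to\ft^b$ is injective, and its image is complementary to the invariant part of $N_x$. Thus $d\bar f_x$ is an isomorphism on invariant parts.

The anti-invariant part of $d\bar f_x$ maps a space of dimension $2a$ to one of dimension $2a-2j$. We make it surjective by adding a small cut-off linear function of the anti-invariant coordinates. This does not change $\bar f$ on the fixed set. The involution is free elsewhere, so a further small equivariant perturbation makes the section transverse.

Its zero set is now a closed $2j$-manifold, possibly disconnected, with an involution that has an odd number of isolated fixed points. Suppose that $j>0$. Remove invariant balls around the fixed points and take the quotient. The result is a compact manifold bounded by an odd number of copies of $\R P^{2j-1}$. The class $\alpha$ of the double cover then has $\alpha^{2j-1}$ evaluating to $1\in\Z/2\Z$ on the boundary, which is impossible. Hence $j=0$. The zeros that are not fixed occur in pairs, so $n(\beta)=1$.
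\end{proof}

\subsection{Positive spherical classes}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Since $\ind(\Ad\beta_0)=2\ind(\chi)$, Propositions \ref{invariance} and \ref{reducible} give $n(\beta_1)=1$. Suppose that $\langle\Ad\beta_1(\theta)v,v\rangle>0$. We work with the single representation $\beta_1$.

For every $x\in M$, the class $S\otimes v\in H_2(Y;\Ad\rho_x)$ has self-intersection $\langle\Ad\beta_1(\theta)v,v\rangle$. On $Z_x$, the functional $\varphi_x$ is the cup product with the Poincar\'e dual of this class. So $Z_x\cap\ker\varphi_x$ is the orthogonal complement of a positive vector, and $c_x(v)=4a-1$.

Choose a continuous family $N'$ of maximal $v$-negative subspaces, and put $N=N'\cap\ker\varphi$. Each $N_x$ is $0$-negative, so it has codimension at least $4a$. Hence $N$ is a continuous family of maximal $0$-negative subspaces, and $\varphi$ trivializes the line bundle $N'/N$. Extend $N'$ and $\varphi$ to a neighborhood of $M$. Let $u$ be a compactly supported section of $N'/N\subset\fu^b/N$ that is nowhere zero on $M$.

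At a zero $x$ of $\bar f+u$ we have $f(x)\in N'_x$, so $x\in M$ by Lemma \ref{same-zeros}. But on $M$ the section $\bar f+u$ equals $u$. It therefore has no zeros, and $n(\beta_1)=0$. This is a contradiction.
\end{proof}

\section{Knots with diffeomorphic traces}\label{sec:knots}

Fix $g\ge1$ and $k>3g$. We write $[p,q]=pqp^{-1}q^{-1}$, and $\nc{p}$ for the normal closure of $p$.

\subsection{A group with two normal generators}

Let $\mathcal F$ be the free group on $\mu,\nu,z,x_1,y_1,\dots,x_k,y_k$. Define words
\[
    \nu_0=\mu,\qquad \nu_i=[\nu_{i-1},x_i]\,[\nu_{i-1},y_i]^{-1}\,\nu_{i-1}\qquad(1\le i\le k).
\]
They all lie in $\nc\mu$, and none involves the letters $\nu$ or $z$. Set
\[
    \Gamma=\langle\mu,x_1,y_1,\dots,x_k,y_k\mid x_i=[\nu_{i-1},x_i],\ y_i=[\nu_{i-1},y_i]\rangle.
\]
In $\Gamma$ we have
\begin{equation}\label{eq:relations}
    \nu_{i-1}x_i\nu_{i-1}^{-1}=x_i^2,\qquad
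    \nu_{i-1}y_i\nu_{i-1}^{-1}=y_i^2,\qquad
    \nu_i=x_iy_i^{-1}\nu_{i-1}.
\end{equation}
In particular $H_1(\Gamma)\cong\Z$, and all the $\nu_i$ represent the same generator.

\begin{lemma}\label{weight}
    Each of $\mu$ and $\nu_k$ normally generates $\Gamma$.
\end{lemma}

\begin{proof}
For $\mu$ this is clear from the presentation. In a quotient where $\nu_i=1$, the element $\nu_{i-1}$ is the inverse of $x_iy_i^{-1}$ and so commutes with it. Then \eqref{eq:relations} gives $x_i^2y_i^{-2}=x_iy_i^{-1}$. Hence $x_iy_i^{-1}=1$ and $\nu_{i-1}=1$. By induction, killing $\nu_k$ kills $\mu$.
\end{proof}

Let $\Gamma^+$ be the subgroup of index two in $\Gamma$, and put $\widehat\Gamma=\Gamma^+/\nc{\mu^2}$. There is a homomorphism from $\Gamma$ to the dihedral group of order six that sends $\mu$ to a reflection and the $x_i,y_i$ to arbitrarily prescribed rotations. Restricting these homomorphisms to $\Gamma^+$ gives a group $\mathcal L\cong\mathbb F_3^{2k}$ of characters of $\widehat\Gamma$, with coordinates $\chi(x_i),\chi(y_i)$. Each $\nu_i$ maps to a reflection, so $\chi(\nu_i^2)=1$ for all $\chi\in\mathcal L$.

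\begin{lemma}\label{path}
    Every subspace of $\mathcal L$ of codimension less than $k$ contains a character $\chi$ with the following property. There is a real analytic path $\beta_s\colon\widehat\Gamma\to U(2)$ such that $\beta_0=\chi\oplus1$ and $\beta_1(\nu_k^2)$ is an element of $SU(2)$ of trace $-1/4$.
\end{lemma}

\begin{proof}
Filter $\mathcal L$ by the subspaces of characters that are trivial on $x_l,y_l$ for all $l>i$. There are $k$ graded pieces, so the given subspace fills one of them. Thus for some $i$ it contains a character with
\[
    \chi(x_i)=\chi(y_i)=e^{2\pi\sqrt{-1}/3},\qquad \chi(x_l)=\chi(y_l)=1\quad(l>i).
\]

Let $\Gamma_i$ be defined like $\Gamma$, using only the first $i$ pairs of generators. Killing the later pairs maps $\Gamma$ onto $\Gamma_i$ and sends $\nu_k$ to $\nu_i$. Put $\delta=\nu_{i-1}^2$. The Reidemeister-Schreier method, with transversal $\{1,\nu_{i-1}\}$, gives
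\[
    \Gamma_i^+=\langle\Gamma_{i-1}^+,x_i,y_i\mid\delta x_i\delta^{-1}=x_i^4,\ \delta y_i\delta^{-1}=y_i^4\rangle.
\]
Let $p=\chi(x_i)\oplus1$, and let $q_s$ be the conjugate of $p$ by the real rotation through $\pi s/4$. Define $\beta_s$ to be $\chi\oplus1$ on $\Gamma_{i-1}^+$, and set $\beta_s(x_i)=p$ and $\beta_s(y_i)=q_s$. The relations hold because $\beta_s(\delta)=p^3=q_s^3=1$. Also $\beta_s(\mu^2)=1$, so $\beta_s$ defines a representation of $\widehat\Gamma$.

By \eqref{eq:relations}, we have $\nu_i^2=x_iy_i^{-1}x_i^2y_i^{-2}\delta$. Hence $\beta_s(\nu_k^2)=[p,q_s^{-1}]$. After rescaling into $SU(2)$, the matrices $p$ and $q_1^{-1}$ each have trace $1$, and their product has trace $1/2$. The Fricke identity gives the trace of their commutator as
\[
    1+1+\tfrac14-\tfrac12-2=-\tfrac14.\qedhere
\]
\end{proof}

Map $\mathcal F$ onto $\Gamma$ by sending $\nu$ to $\nu_k$, sending $z$ to $1$, and sending the other generators to themselves. We regard Fox derivatives as elements of $\Z[\Gamma]$ by means of this map.

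\begin{lemma}\label{relator}
    There are an element $\epsilon\in\Z[\Gamma]$ and a word $r\in\nu\mu^{-1}\,[\nc\mu,\nc\nu]\subset\mathcal F$ that is trivial in $\Gamma$ and satisfies
    \[
        \partial r/\partial\nu=1+\epsilon,\qquad\partial r/\partial z=\epsilon^2.
    \]
\end{lemma}

\begin{proof}
By Lemma \ref{weight}, both $\nc\mu$ and $\nc\nu$ map onto $\Gamma$, so their commutator subgroup maps onto $[\Gamma,\Gamma]$. The indicated coset therefore contains a word $r'$ that is trivial in $\Gamma$. Deleting every occurrence of $z$, we may assume that $r'$ does not involve $z$. Its exponent sum in $\nu$ is one, so $\epsilon=\partial r'/\partial\nu-1$ lies in the augmentation ideal.

For $p\in\nc\mu$ and $q\in\nc\nu$, the word $[p,[q,z]]$ lies in $[\nc\mu,\nc\nu]$ and is trivial in $\Gamma$. Its derivative in $\nu$ is zero, and its derivative in $z$ is $(p-1)(q-1)$. These elements additively generate the square of the augmentation ideal. Multiplying $r'$ by suitable words of this form and their inverses gives $r$.
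\end{proof}

\subsection{The link}

The construction depends on an integer $m>0$ and a knot $A$, both to be chosen in Proposition \ref{choices}. Begin with a dotted unlink whose meridians are the generators of $\mathcal F$. Let $B$ and $G$ be the components with meridians $\mu$ and $\nu$, respectively. Call the other components \textit{auxiliary}.

Take a meridian of each auxiliary component. By pushing fingers across $B$ only, arrange that these circles represent
\[
    z,\qquad x_i[\nu_{i-1},x_i]^{-1},\qquad y_i[\nu_{i-1},y_i]^{-1}.
\]
This is possible because the commutators lie in $\nc\mu$. Tie a local copy of $A$ in each circle and give it framing $-m$. These are the \textit{auxiliary $2$-handles}. When $B$ is erased, the fingers retract and the auxiliary handles cancel geometrically in pairs.

Next add a $0$-framed circle $R$ representing the word $r$ of Lemma \ref{relator}. Start with a band sum of meridians of $G$ and $B$ representing $\nu\mu^{-1}$. The remaining factor of $r$ is a product of commutators, each between a conjugate of $\mu^{\pm1}$ and a conjugate of $\nu^{\pm1}$. Insert each commutator by a Borromean move on three strands, one from each of $R,B,G$, in a neighborhood of an embedded tree. Choose the trees to be disjoint from each other and from the auxiliary circles. A Borromean move is an isotopy once one of its strands is erased. So the following holds in the complement of the auxiliary circles.
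\begin{equation}\label{eq:rgb}
    \parbox{0.8\textwidth}{After $G$ is erased, $R$ is isotopic to a meridian of $B$. After $B$ is erased, $R$ is isotopic to a meridian of $G$.}
\end{equation}

Surgery on all the auxiliary circles gives $S^3$, in which we now regard $R\cup B\cup G$ as a link. Its components have linking number zero with every auxiliary circle. So their $0$-framings are unchanged, and $B$ and $G$ still have linking number zero. This is a link of the type used by Piccirillo \cite{Pic19}.

Let $J$ be the connected sum of $g$ right-handed trefoils, so that $\sigma(J)=-2g$. Obtain $G_J$ by tying $J$ locally in $G$. By \eqref{eq:rgb}, $0$-surgery on any one of $R\cup G$, $R\cup G_J$ and $R\cup B$ gives $S^3$. Let $K_0$ and $K$ be the images of $B$ after the first and second of these surgeries. Let $K_0'$ and $K'$ be the images of $G$ and $G_J$ after the third. Thus $K'=K_0'\#J$.

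Let $W$ be the handlebody given by the full diagram, without $J$. In it $B$ and $G$ are dotted and $R$ is a $2$-handle. The map $\mathcal F\to\Gamma$ induces a surjection $\pi_1(W)\to\Gamma$.

\begin{lemma}\label{traces}
    The manifold $W$ is the exterior of a smooth slice disk for $K_0$ with meridian $\mu$, and $K_0'$ is smoothly slice. Moreover, $X_0(K)$ and $X_0(K')$ are orientation-preservingly diffeomorphic.
\end{lemma}

\begin{proof}
Erase $B$ from the diagram of $W$. Then $R$ cancels $G$ by \eqref{eq:rgb}, and the auxiliary handles cancel, leaving $B^4$. In this ball $B$ becomes $K_0$, and its standard disk has exterior $W$. If we erase $G$ instead, then $R$ is a $0$-framed meridian of $B$. Cancelling this pair erases $B$, and again we obtain $B^4$. The standard disk of $G$ is then a slice disk for $K_0'$.

For the last assertion, put a dot on the unknot $R\subset S^3$ and attach $0$-framed $2$-handles along $B$ and $G_J$. By \eqref{eq:rgb}, either $2$-handle cancels the $1$-handle. The two cancellations exhibit the manifold as a trace of $K$ and as a trace of $K'$. Both framings are zero, since the linking matrix of $B\cup G_J$ vanishes.
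\end{proof}

\subsection{The double branched cover}

Let $Q$ be the double cover of $B^4$ branched along the slice disk for $K_0$. It is a rational homology ball, and $\Sigma=\partial Q$ is the double branched cover of $K_0$. It consists of a $1$-handlebody together with two lifts of each $2$-handle of $W$. There are surjections
\[
    \pi_1(\Sigma)\longrightarrow\pi_1(Q)\longrightarrow\widehat\Gamma,
\]
through which we pull back representations. The meridian $\nu$ of $G$ has linking number one with $K_0$. Its preimage in $\Sigma$ is a single circle $\gamma$, which maps to the conjugacy class of $\nu_k^2$ in $\widehat\Gamma$.

Part (b) below uses knots of large signature to exclude unwanted characters. This is a standard device in Casson-Gordon theory; compare \cite{Gil82,Lit84}.

\begin{proposition}\label{choices}
    The integer $m$ and the knot $A$ can be chosen so that the following hold.
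    \begin{enumerate}[label=(\alph*)]
        \item Every orthogonal representation $V$ of $\widehat\Gamma$ has $\ind(V)=0$ on $\Sigma$.
        \item Every character $\chi$ of $\pi_1(\Sigma)$ that does not extend over $Q$ has $\ind(\chi)>0$.
    \end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be any $\widehat\Gamma$-module. A handle $2$-chain of $Q$ with coefficients in $V$ is a $2$-chain of $W$ with coefficients in the induced $\Gamma$-module. Let $u$ be a cycle, with coordinates $u_r$ and $u_z$ at the handles representing $r$ and $z$. No other relator involves $\nu$ or $z$, so Lemma \ref{relator} gives
\[
    u_r(1+\epsilon)=0,\qquad u_r\epsilon^2+u_z=0.
\]
It follows that
\begin{equation}\label{eq:cycle}
    u_r=-u_z.
\end{equation}

For (a), first take $m=0$ and $A$ trivial. The twisted intersection form of $Q$ is the restriction to cycles of a form on handle chains. That form is given by a fixed matrix over $\Z[\widehat\Gamma]$, which records the intersections of the spine with a push-off. Its operator norm is bounded by a constant $c$ that is independent of the orthogonal representation $V$.

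Lowering the auxiliary framings by $m$ subtracts $m$ from the corresponding diagonal entries. Local knotting does not change the matrix. Write $u_{\mathrm{aux}}$ for the auxiliary coordinates of a cycle $u$. Then $|u|^2\le2|u_{\mathrm{aux}}|^2$ by \eqref{eq:cycle}, so
\[
    u\cdot u\le(2c-m)|u_{\mathrm{aux}}|^2.
\]
Fix $m>2c$. For every $A$ and $V$, the form on $H_2(Q;V)\cong H^2(Q,\Sigma;V)$ is then negative definite. Also $H^1(Q,\Sigma;V)\cong H_3(Q;V)=0$, because $Q$ has no $3$-handles. Lemma \ref{index-formula} proves (a).

For (b), recall that a character of $\pi_1(\Sigma)$ extends over $Q$ exactly when it is trivial on the belt circles of all the $2$-handles. Its values on these circles form a handle $2$-cycle with coefficients in $U(1)$. By \eqref{eq:cycle}, a character that does not extend is nontrivial on the belt circle of some lifted auxiliary handle.

Let $\Sigma^0$ be the manifold obtained with our fixed $m$ and with $A$ trivial, and put $d=|H_1(\Sigma^0;\Z)|$. We obtain $\Sigma$ from $\Sigma^0$ by replacing a neighborhood of each auxiliary belt circle $\ell$ by the exterior of $A$. This identifies the characters of the two manifolds. Suppose that $\Delta_A$ has no zero at a $d$th root of unity. The satellite formulas (compare \cite{Lit84}) give
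\[
    h^1(\Sigma;\chi)=h^1(\Sigma^0;\chi),\qquad
    \sigma(\Sigma;\chi)=\sigma(\Sigma^0;\chi)+\sum_\ell\sigma_A(\chi(\ell)),
\]
where $\sigma_A$ is the Levine-Tristram signature and $\sigma_A(1)=0$. The first formula follows from the Mayer-Vietoris sequence. For the second, take a signature-zero filling of the $0$-surgery on $A$ whose fundamental group is $\Z$, generated by the meridian. Its twisted signatures are the values of $\sigma_A$. Glue one copy to $\Sigma^0\times[0,1]$ along a neighborhood of each $\ell$, and apply \eqref{eq:aps}.

A knot with Seifert matrix $\begin{psmallmatrix}-1&1\\0&-d^2\end{psmallmatrix}$ has a negative definite Levine-Tristram form at every $d$th root of unity other than $1$. Let $A$ be a connected sum of many copies of it. There are only finitely many characters. So \eqref{eq:index} is positive for each character that is nontrivial on some $\ell$, once the number of copies is large enough.
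\end{proof}

\section{Genus bounds}\label{sec:bounds}

Choose $m$ and $A$ as in Proposition \ref{choices}. The signature of a knot is determined by its oriented $0$-surgery, so Lemma \ref{traces} gives
\begin{equation}\label{eq:signature}
    \sigma(K)=\sigma(K')=\sigma(J)=-2g.
\end{equation}

\begin{lemma}\label{filling}
    If $\gfour(K)\le g$, then $\Sigma$ has a negative filling $Y$ with $b_2(Y)=3g$ and with a class $S\in\pi_2(Y)$ such that
    \[
        \lambda(S,S)=-(1+\gamma+\gamma^{-1}).
    \]
\end{lemma}

\begin{proof}
Let $Y_0$ be the double cover of $B^4$ branched along a locally flat genus-$g$ surface bounded by $K$. Then $H_1(Y_0;\Z)$ has odd order, $b_2(Y_0)=2g$, and $\sigma(Y_0)=\sigma(K)$. By \eqref{eq:signature}, $Y_0$ is negative definite.

The exterior of $K$ contains $g$ disjoint trefoil exteriors, one for each summand of $J$. In each of them, attach a $(-1)$-framed $2$-handle along a null-homologous crossing circle that unknots the trefoil. This gives a cobordism from $(S^3,K)$ to $(S^3,K_0)$. Each trefoil exterior becomes a solid torus whose core is a parallel copy of $\nu$.

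Seen from the $K_0$ end, each handle is attached along a Whitehead curve in one of these solid tori. Its core and a null-homotopy of the curve in the solid torus form a spherical class. The equivariant self-intersection of this class is symmetric, has augmentation $-1$, and presents the Alexander module of the trefoil \cite[Section 7.C]{Rol76}. It therefore equals $1-\nu-\nu^{-1}$.

Glue the double branched cover of this cobordism to $Y_0$. The result has boundary $\Sigma$. Each solid torus lifts to a solid torus whose core is parallel to $\gamma$. Each spherical class lifts to two classes $S_1,S_2$. With suitable base paths,
\[
    \lambda(S_1,S_1)=\lambda(S_2,S_2)=1,\qquad\lambda(S_1,S_2)=-(1+\gamma^{-1}).
\]
Each of the two lifts of a Whitehead curve is an unknot in a ball of the covering solid torus. So $S_1$ is represented by an embedded sphere of square $+1$. Blow down these $g$ disjoint spheres, and call the result $Y$. The projection $S$ of $S_2$ to $\pi_2(Y)$ satisfies
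\[
    \lambda(S,S)=1-(1+\gamma)(1+\gamma^{-1})=-(1+\gamma+\gamma^{-1}).
\]

The rational intersection form of $Y$ is the sum of that of $Y_0$ and $g$ copies of $\langle-3\rangle$. Only $2$-handles were attached, and blowing down does not change the fundamental group. So $H_1(Y;\Z)$ is a quotient of $H_1(Y_0;\Z)$, and $Y$ is a negative filling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The traces are diffeomorphic by Lemma \ref{traces}. The knot $K'$ is smoothly concordant to $J$, so \eqref{eq:signature} gives $\gfour(K')=\gsm(K')=g$.

Suppose that $\gfour(K)\le g$, and take $Y$ and $S$ from Lemma \ref{filling}. By Propositions \ref{reducible} and \ref{choices}(b), every character of $\pi_1(\Sigma)$ that extends over $Y$ extends over $Q$. All characters in $\mathcal L$ extend over $Q$. By Lemma \ref{linear-conditions}, those that extend over $Y$ form a subspace of codimension at most $3g<k$.

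Choose $\chi$ in this subspace and a path $\beta_s$ as in Lemma \ref{path}. Proposition \ref{choices}(a) gives $\ind(\Ad\beta_s)=0$ for every $s$. Since $\beta_1(\gamma)\in SU(2)$ has trace $-1/4$, the map $\Ad\beta_1(\gamma)$ rotates a plane in $\fu$ through an angle $\psi$ with
\[
    2\cos\psi=\tfrac1{16}-2.
\]
On this plane, $\theta=-(1+\gamma+\gamma^{-1})$ acts as multiplication by $15/16>0$. This contradicts Theorem \ref{obstruction}. Hence $\gfour(K)>g$.

Finally, the determinant of $K$ is $3^g|H_1(\Sigma;\Z)|$, which is at least $|\mathcal L|=3^{2k}$. Letting $k$ grow gives infinitely many pairs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-shake}]
Close up a smooth genus-$g$ slice surface for $K'$ in $X_0(K')$. Its image in $X_0(K)$ is a smooth generating surface, so $\gsh(K)\le g$.

Conversely, take a generating surface of genus $h$ that meets the cocore transversely in $2l+1$ points. Puncturing it there gives a connected surface in $B^4$ with first Betti number $2h+2l$. Its boundary consists of $2l+1$ untwisted parallel copies of $K$, of which $l$ are reversed. This link has signature $\sigma(K)$ and nullity $2l$. The Murasugi-Tristram inequality \cite{Tri69}, in its locally flat form \cite[Corollary 3.15]{CNT}, gives $2g+2l\le2h+2l$. Hence $\gsh(K)=g$.
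\end{proof}

\section{Scope of the obstruction and further questions}\label{sec:scope}

\subsection{The size of the gap}
The count needs a definite filling. For this reason the examples have equality in the signature bound, and the argument shows only that $\gfour(K)-\gsh(K)\ge1$. The double cover branched along a surface of genus $g+1$ has $b^+=1$. The reducible solutions in Proposition \ref{reducible} can then be perturbed away.

\begin{question}
    Is $\gfour(K)-\gsh(K)$ bounded over all knots? Can it equal two?
\end{question}

\subsection{The genus-zero case}
We do not decide whether every topologically $0$-shake slice knot is topologically slice \cite[Problem 1.57(a)]{BKR26}. Lemma \ref{filling} uses only the homology of $B^4$, so our lower bound holds equally for surfaces in any integral homology $4$-ball. On the other hand, surgery on a generating sphere in $X_0(K)$, followed by attaching a $2$-handle along a meridian of $K$, gives a homology $4$-ball in which $K$ is slice.

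Thus the implication
\[
    \gsh(K)\le g\quad\Longrightarrow\quad K\text{ bounds a locally flat genus-$g$ surface in a homology $4$-ball}
\]
holds for $g=0$ and fails for every $g\ge1$. An obstruction in genus zero would have to distinguish $B^4$ from other homology balls.

\end{document}
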